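\documentclass[11pt,a4paper]{article}
\usepackage{amsthm,amsmath,amssymb,mdframed}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}

\newtheorem{ftheo}{Theorem}
\newenvironment{fthm}{\begin{mdframed}\begin{ftheo}}{\end{ftheo}\end{mdframed}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\A}{\mathcal A}\newcommand{\C}{\mathcal C}\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}\newcommand{\I}{\mathcal I}\newcommand{\K}{\mathcal K}
\newcommand{\U}{\mathcal U}\newcommand{\cC}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\w}{\mathfrak w}\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Mor}{Mor}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\End}{End}
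\DeclareMathOperator{\add}{add}\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\fib}{fib}\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\rad}{rad}

\title{The cluster category of a braid variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an additive categorification of the cluster algebra of every simply-laced braid variety. The category is cut out by two $t$-structures in the derived category of the preprojective algebra and depends only on the braid. We show that it is Frobenius and stably $2$-Calabi--Yau, that each Demazure weave gives a cluster-tilting object whose quiver is the weave quiver, and that its objects define regular functions on the braid variety, among them all cluster monomials. We also identify the $3$-Calabi--Yau part of a weave schober with the category of the unique rigid potential on the weave quiver, and prove the duality between Lusztig cycles and their duals conjectured by Casals and Christ. The categorical statements hold in all symmetric Kac--Moody types.
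\end{abstract}

\tableofcontents

\section{Introduction}

This article attaches a Frobenius category $\C_\beta$ to a positive braid $\beta$ and proves that it categorifies the cluster algebra $\cC[X(\beta)]$ of the braid variety. The definition of $\C_\beta$ involves no weave, quiver or potential. Demazure weaves enter afterwards, as a source of cluster-tilting objects, and the global sections of a weave schober turn out to be a resolution of $\C_\beta$ which can be rebuilt from any one cluster-tilting object.

\subsection{Scientific context}

Braid varieties generalize unipotent cells, open Richardson varieties and double Bott--Samelson cells. Their coordinate rings are cluster algebras, with one seed for each Demazure weave \cite{CGG}. For reduced words, additive categorifications come from modules over the preprojective algebra \cite{GLS06,BIRS,Lec}. Higgs categories \cite{Wu} provide a general framework once an ice quiver with potential has been chosen, and Christ \cite{Chr} used perverse schobers to treat local systems on surfaces. On the monoidal side, braid varieties are studied in \cite{Bi}.

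The closest work is that of Casals and Christ \cite{CC}. In Type A, they associate a perverse schober to a Demazure weave, lift the Lusztig cycles to a simple-minded collection of global sections, and study the dual silting collection. The lecture notes \cite{Cas} present this as an additive categorification. The results that would relate it to the cluster algebra are announced in \cite[Section 1.3]{CC} and left to a sequel. They are the construction of cluster-tilting objects, the comparison of $\Ext$-groups with the weave quiver, and the mirror description by a Ginzburg algebra. In addition, \cite[Section 9.3]{CC} conjectures a duality between Lusztig cycles and dual Lusztig cycles.

We prove these statements in every simply-laced type, with the Ginzburg description given for the $3$-Calabi--Yau part. We also describe the resulting category intrinsically, and obtain structural results for all of its cluster-tilting objects, whether or not they can be reached from a weave.

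\subsection{The main results}

Let $\Gamma$ be a finite graph without loops. Let $\D$ be its $2$-Calabi--Yau category, generated by the simple modules $S_i$ of the derived preprojective algebra, with its standard $t$-structure. Write $\Tw_S$ for the twist along a spherical object $S$. For a positive word $\beta=s_{i_1}\cdots s_{i_\ell}$ put
\[
\Phi_\beta:=\Tw_{S_{i_\ell}}^{-1}\cdots\Tw_{S_{i_1}}^{-1},
\]
and let $\delta$ be a reduced word for the Demazure product of $\beta$. The category that we study is
\begin{equation}\label{eq:C}
\boxed{\ \C_\beta:=\{X\in\D^{\le0}\ :\ \Phi_\delta\Phi_\beta^{-1}(X)\in\D^{\ge1}\}.\ }
\end{equation}
It is closed under extensions in $\D$, so it is extriangulated \cite{NP}, and $\Ext^1(X,Y)\cong\Ext^1(Y,X)^*$ for its objects.

A Demazure weave $\w:\beta\to\delta$ has $m=\ell(\beta)-\ell(\delta)$ trivalent vertices. We denote by $\E_\w$ the category of global sections of its schober and by $F:\E_\w\to\D$ the evaluation at the external edge. Let $P_1,\dots,P_m$ be the silting collection dual to the categorical Lusztig cycles. These notions are recalled in Sections \ref{sec:directed} and \ref{sec:weaves}. Put $T_\w:=\bigoplus_jF(P_j)$.

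\medskip
\noindent{\bf (A)} The first result is the categorification theorem.

\begin{fthm}[Additive categorification]\label{thm:1}
Let $\w:\beta\to\delta$ be a Demazure weave.
\begin{enumerate}
\item[(1)] The category $\C_\beta$ is Frobenius. Every basic maximal rigid object is cluster-tilting and has $m$ indecomposable summands. Its quiver has no loops and no $2$-cycles through a mutable vertex, and mutation of objects induces mutation of quivers.
\item[(2)] The object $T_\w$ is cluster-tilting. Its projective summands correspond to the frozen vertices of $\w$, and its quiver is the weave quiver, up to arrows between frozen vertices.
\item[(3)] Suppose that $\Gamma$ is of type ADE. There is a map $X\mapsto\varphi_X$ from the objects of $\C_\beta$ to $\cC[X(\beta)]$, independent of $\w$, such that $\varphi_{X\oplus Y}=\varphi_X\varphi_Y$. It sends the summands of $T_\w$ to the cluster variables of $\w$, and it restricts to a bijection from reachable rigid objects to cluster monomials. The functions $\varphi_X/\varphi_Y$, with $Y$ projective, span $\cC[X(\beta)]$.
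\end{enumerate}
\end{fthm}

\noindent Here a rigid object is reachable if it lies in $\add T$ for some $T$ obtained from $T_\w$ by mutations. The function $\varphi_X$ is given by a Caldero--Chapoton formula, which in this setting is an Euler-characteristic count of global sections of the schober with boundary value $X$.

\medskip
\noindent{\bf (B)} The second result is the mirror description of the weave schober.

\begin{fthm}[Weave schobers and Ginzburg algebras]\label{thm:2}
Let $\w:\beta\to\delta$ be a Demazure weave, $T\in\C_\beta$ any basic cluster-tilting object, and $Q$ the mutable part of its quiver.
\begin{enumerate}
\item[(1)] There is an equivalence $\E_\w\simeq\per\,\tau_{\le0}\Mor_\D(T,T)$.
\item[(2)] The quiver $Q$ has a rigid potential $W$, unique up to right equivalence. Its Jacobian algebra is the stable endomorphism algebra of $T$, and
\[
\ker F\simeq D^{\rm fd}\big(\widehat\Gamma(Q,W)\big),
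\]
where $\widehat\Gamma(Q,W)$ is the completed Ginzburg algebra. For $T=T_\w$, the mutable categorical Lusztig cycles correspond to the simple modules.
\item[(3)] Let $V'_1,\dots,V'_n$ be any spherical objects with $\Tw_{V'_1}\cdots\Tw_{V'_n}\simeq\Phi_\delta\Phi_\beta^{-1}$. If their directed category has an exact silting object, in the sense of Definition \ref{def:exact}, then it is equivalent to $\E_\w$.
\end{enumerate}
\end{fthm}

\noindent By uniqueness, $W$ agrees with any rigid potential constructed by other means on the same quiver, such as those of Casals and Gao \cite{CG} for positive braid closures in Type A.

\medskip
\noindent{\bf (C)} The third result settles the conjecture in \cite[Section 9.3]{CC}.

\begin{fthm}[Duality of weave cycles]\label{thm:3}
The Lusztig cycles $\gamma_i$ and the dual Lusztig cycles $\rho_j$ of any Demazure weave satisfy $\langle\gamma_i,\rho_j\rangle=\delta_{ij}$.
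\end{fthm}

\subsection{A comment on the method and its scope}

Two observations drive the proofs.
\begin{itemize}
\item[$(i)$] A weave ends at a reduced word, and this forces $F$ to be $t$-exact. Truncating the right adjoint of $F$ then lifts each object of $\C_\beta$ to a two-term complex in $\E_\w$. This plays the role of the fundamental domains of \cite{Ami,Wu}.
\item[$(ii)$] The category $\E_\w$ has a full exceptional collection, so its Hochschild homology is as small as possible. This excludes loops and $2$-cycles, and gives rigidity of the potential, for all seeds at once.
\end{itemize}
We do not prove that every rigid object is reachable, we do not treat non-simply-laced types, and we do not construct the symplectic model proposed in \cite{CC}. Outside types ADE, our proof of Theorem \ref{thm:1}.(3) gives functions in the upper cluster algebra of the weave quiver, and we make no claim about coordinate rings.

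\medskip
\noindent{\bf Organization of the paper}: Section \ref{sec:prelim} collects the results that we quote. Sections \ref{sec:directed}--\ref{sec:char} concern an arbitrary sequence of spherical objects and make no use of weaves. Section \ref{sec:weaves} proves exactness for weave schobers, and Section \ref{sec:int} computes intersection numbers. The three theorems are assembled in Section \ref{sec:proofs}.

\medskip
\noindent{\bf Notation}: We work with pretriangulated dg categories over $\cC$. Gradings are cohomological, whereas those in \cite{CC} are homological. We write $\Mor$ for morphism complexes, $\chi$ for the Euler form, and $\mathcal X*\mathcal Y$ for the extensions with subobject in $\mathcal X$ and quotient in $\mathcal Y$. An object is rigid if $\Ext^1(X,X)=0$. An object $T\in\C$ is cluster-tilting if $\add T=\{X\in\C:\Ext^1(T,X)=0\}$. We put $[a]_+=\max(a,0)$.

\section{Preliminary ingredients}\label{sec:prelim}

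\subsection{Weaves and their cycles}\label{ssec:weaves}

The Coxeter group of $\Gamma$ has $m_{st}=2,3,\infty$ according to whether $s$ and $t$ are joined by $0$, $1$ or more edges. A Demazure weave $\w:\beta\to\delta$ is a sequence of moves $ss\to s$, $st\to ts$ and $sts\to tst$. They are drawn from top to bottom as $3$-, $4$- and $6$-valent vertices. The trivalent vertices are $p_1,\dots,p_m$, from bottom to top.

A cycle assigns an integer weight to each edge. The Lusztig cycle $\gamma_i$ vanishes above $p_i$, has weight $1$ on the edge below $p_i$, and propagates downwards by the rules
\begin{equation}\label{eq:trop}
(a,b)\mapsto\min(a,b),\qquad(a,b)\mapsto(b,a),\qquad(a_1,a_2,a_3)\mapsto(a_2+a_3-\mu,\ \mu,\ a_1+a_2-\mu),
\end{equation}
where $\mu=\min(a_1,a_3)$. The vertex $p_i$ is frozen if $\gamma_i$ is non-zero on $\delta$, and mutable otherwise.

Fix two cycles $c,c'$. If $f,g$ are quantities attached to $c$, and $f',g'$ are the corresponding quantities for $c'$, write $f\wedge g:=fg'-gf'$. The local intersection numbers of \cite[Sections 4.5--4.6]{CGG} are the following.
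\begin{itemize}
\item At a trivalent vertex with weights $a,b,e$ on the upper left, upper right and lower edges, $\sharp=a\wedge e+e\wedge b-a\wedge b$.
\item At a $6$-valent vertex, $\sharp$ is the value of $\frac12(a_1\wedge a_2+a_2\wedge a_3-a_1\wedge a_3)$ on the upper edges minus its value on the lower edges.
\item At a $4$-valent vertex, $\sharp=0$.
\end{itemize}
Their sum over all vertices is $\langle c,c'\rangle$. For a horizontal slice with word $\eta=s_{i_1}\cdots s_{i_l}$ and weights $a_1,\dots,a_l$, put
\[
r_j:=s_{i_l}\cdots s_{i_{j+1}}(\alpha_{i_j}),\qquad \sharp_\eta:=\tfrac12\sum_{i<j}(a_i\wedge a_j)\,(r_i,r_j),
\]
where $\alpha_i$ are the simple roots and $(\cdot,\cdot)$ is the Cartan form. Reading the roots from the other end of the word gives the same pairings. The exchange matrix of $\w$ is $\varepsilon_{ij}:=\langle\gamma_i,\gamma_j\rangle+\sharp_\delta(\gamma_i,\gamma_j)$.

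\begin{theorem}[{\cite[Theorem 1.1 and Sections 4--5]{CGG}}]\label{thm:CGG}
Let $\Gamma$ be of type ADE. Each weave $\w$ determines a seed $(A_1,\dots,A_m;\varepsilon)$ whose cluster algebra and upper cluster algebra, with frozen variables inverted, both equal $\cC[X(\beta)]$. Any two weaves are related by weave equivalences, which preserve the seed, and weave mutations. A weave mutation exchanges the two weaves $sss\to s$ and mutates the seed at the upper of the two trivalent vertices.
\end{theorem}

\subsection{The category \texorpdfstring{$\D$}{D}}

Let $\D$ be the thick subcategory generated by the simple modules $S_i$ in the derived category of the $2$-Calabi--Yau completion of any orientation of $\Gamma$ \cite{Kel}. It is proper and has a right $2$-Calabi--Yau structure \cite[Theorem 3.1]{BD}. This is a map $HC(\D)\to\cC[-2]$ on the cyclic complex which induces equivalences $\Mor(X,Y)\simeq\Mor(Y,X)^*[-2]$.

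The standard heart $\A$ consists of the nilpotent modules over the preprojective algebra. Its simples $S_i$ are $2$-spherical, and $K_0(\D)$ is the root lattice, with $\chi$ the Cartan form. The twists $\Tw_SX=\cof(\Mor(S,X)\otimes S\to X)$ satisfy $\Tw_S^{-1}S\simeq S[1]$, and the $\Tw_{S_i}$ satisfy the braid relations \cite{ST}. Note that $\Phi_{\beta\beta'}=\Phi_{\beta'}\Phi_\beta$.

In any proper dg category we use the two semi-twists of \cite{CC}:
\[
\sigma_Y(X):=\cof\big(\tau_{\le0}\Mor(Y,X)\otimes Y\to X\big),\qquad
\nu_Y(X):=\fib\Big(X\to\bigoplus_{r\ge1}\Ext^r(X,Y)^*\otimes Y[r]\Big).
\]

\subsection{Silting objects}

Let $\E$ be smooth and proper. Let $P=P_1\oplus\dots\oplus P_m$ be a basic silting object, that is, a generator with $\Ext^{>0}(P,P)=0$, and put $\Lambda=\End(P)$. We use the following standard facts \cite{AI,AIR,BY,KoY}.
\begin{itemize}
\item[(S1)] There is a bounded $t$-structure with $\Ext^r(P,E)=\Hom(P,H^rE)$ and heart $\operatorname{mod}\Lambda$. Its aisle $\E^{\le0}$ is generated by $\add P$ under extensions and positive shifts, and it determines $P$. Its simples satisfy $\Mor(P_i,L_j)\simeq\delta_{ij}\cC$. The $[P_i]$ and $[L_j]$ are dual bases of $K_0(\E)$.
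\item[(S2)] An object $E\in\E^{\le0}$ lies in $\add P*\dots*\add P[n]$ if and only if $\Ext^{>n}(E,L_j)=0$ for all $j$.
\item[(S3)] Call the objects of $\add P*\add P[1]$ two-term. A two-term object with $\Ext^1(E,E)=0$ is determined by its class in $K_0(\E)$, and it lies in $\add P'$ for some two-term silting object $P'$. The object $P/P_k$ has exactly two completions to a basic two-term silting object, namely $P$ and its left mutation at $k$.
\item[(S4)] Suppose that $\Ext^1(L_k,L_k)=0$. The left mutation replaces $P_k$ by $P_k'=\cof(P_k\to\bigoplus_jP_j^{u_j})$, where $u_j=\dim\Ext^1(L_j,L_k)$. Its aisle is $\{E\in\E^{\le0}:\Hom(E,L_k)=0\}$, and $L_k'=L_k[1]$. The inverse operation, right mutation, has aisle $\E^{\le0}*\add L_k[-1]$.
\end{itemize}

\section{Directed categories and their boundary functor}\label{sec:directed}

Fix spherical objects $V_1,\dots,V_m\in\D$. Their directed category $\E$ is the pretriangulated hull of the dg category with objects $\Delta_1,\dots,\Delta_m$ and
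\[
\Mor(\Delta_i,\Delta_j)=\Mor(V_i,V_j)\ \ (i<j),\qquad\Mor(\Delta_i,\Delta_i)=\cC,\qquad\Mor(\Delta_i,\Delta_j)=0\ \ (i>j).
\]
The $\Delta_i$ form a full exceptional collection, so $\E$ is smooth and proper. By additivity, its Hochschild and cyclic complexes are those of $\cC^m$. Let $F:\E\to\D$ be the functor $\Delta_i\mapsto V_i$, let $G$ be its right adjoint, and put
\[
\Theta:=\cof(FG\to\mathrm{id}),\qquad\K:=\ker F.
\]

\subsection{Calabi--Yau duality}

The weak form of the next lemma appears in \cite[Section 3.1]{CC}. The cyclic form is needed to produce a potential.

\begin{lemma}\label{lem:CY}
There is a functorial triangle
\begin{equation}\label{eq:CY}
\Mor(E,E')\longrightarrow\Mor(FE,FE')\longrightarrow\Mor(E',E)^*[-2].
\end{equation}
In particular $\Ext^r(E,E')\cong\Ext^{3-r}(E',E)^*$ if $E$ or $E'$ lies in $\K$. On $\K$, this duality comes from a right $3$-Calabi--Yau structure.
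\end{lemma}

\begin{proof}
The complex $HC(\E)$ has cohomology in degrees $\le0$, so the composite $HC(\E)\to HC(\D)\to\cC[-2]$ is null-homotopic. A null-homotopy gives a null-homotopy of the composite of the two bimodule maps in \eqref{eq:CY}. Exactness may be checked on the pairs $(\Delta_i,\Delta_j)$. For $i<j$ the first map is an equivalence and the third term vanishes. For $i>j$ the first term vanishes and the second map is an equivalence. For $i=j$ the sequence is $\cC\to\cC\oplus\cC[-2]\to\cC[-2]$.

The functor $\K\to\D$ factors through the subcategory of zero objects, whose cyclic complex is acyclic. We obtain
\[
HC(\K)[1]\longrightarrow\cof\big(HC(\E)\to HC(\D)\big)\longrightarrow\cC[-2].
\]
The associated pairing is the connecting equivalence of \eqref{eq:CY}, so it is non-degenerate.
\end{proof}

The following description of $\Theta$ goes back to \cite[Section 5]{Sei}.

\begin{lemma}\label{lem:theta}
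For every $X\in\D$ we have $\Theta X\simeq\Tw_{V_1}\cdots\Tw_{V_m}X$.
\end{lemma}

\begin{proof}
Put $X_h=\Tw_{V_h}\cdots\Tw_{V_m}X$. By descending induction, we construct $E_h\in\langle\Delta_h,\dots,\Delta_m\rangle$ and a map $FE_h\to X$ with cofiber $X_h$, which induces $\Mor(\Delta_j,E_h)\simeq\Mor(V_j,X)$ for all $j\ge h$. Start with $E_{m+1}=0$. Since $\Mor(\Delta_{h-1},E_h)\simeq\Mor(V_{h-1},FE_h)$, there is a triangle
\[
\Mor(V_{h-1},X_h)[-1]\to\Mor(\Delta_{h-1},E_h)\to\Mor(V_{h-1},X).
\]
Let $E_{h-1}$ be the cofiber of the resulting map $\Mor(V_{h-1},X_h)[-1]\otimes\Delta_{h-1}\to E_h$. The map to $X$ extends to $FE_{h-1}$, and its cofiber is $\Tw_{V_{h-1}}X_h$. The triangle gives the required equivalence for $j=h-1$, and the equivalences for $j\ge h$ are unaffected. Finally $E_1\simeq GX$.
\end{proof}

\subsection{Silting objects from exceptional collections}

\begin{lemma}\label{lem:glued}
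Let $(E_1,\dots,E_m)$ be a full exceptional collection in $\E$, and put
\[
L_j=\sigma_{E_1}\cdots\sigma_{E_{j-1}}E_j,\qquad P_j=\nu_{E_m}\cdots\nu_{E_{j+1}}E_j.
\]
Then $P=\bigoplus P_j$ is a basic silting object with simples $L_j$. Its aisle is generated by the $E_j$ under extensions and positive shifts. The objects $FL_j$ and $FP_j$ are given by the same formulas with $FE_h$ in place of $E_h$.
\end{lemma}

\begin{proof}
The first assertion is proved in \cite[Appendix A.2]{CC} for any proper category with a full exceptional collection. Each $P_j$ is an iterated extension of objects $E_h[r]$ with $r\ge0$. The step $\nu_{E_h}$ kills $\Ext^{>0}(-,E_h)$, and the later steps do not change $\Mor(-,E_h)$. Hence $\Ext^{>0}(P,E_h)=0$, which proves the second assertion. By \eqref{eq:CY}, $F$ is an equivalence on $\Mor(E,E')$ whenever $\Mor(E',E)\simeq0$. This applies to every morphism complex used in the semi-twists.
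\end{proof}

\subsection{Loops and \texorpdfstring{$2$}{2}-cycles}

The use of traces below follows Lenzing \cite{Len}; compare also the argument for $2$-cycles in \cite{GLS06}.

\begin{proposition}\label{prop:loops}
Let $P$ be any basic silting object of $\E$, with simples $L_j$ and $\Lambda=\End(P)$.
\begin{enumerate}
\item[(1)] We have $\rad\Lambda\subset[\Lambda,\Lambda]$. For all $j$, both $L_j$ and $FL_j$ are rigid.
\item[(2)] If $FL_k\simeq0$, then for each $j$ at least one of $\Ext^1(L_j,L_k)$ and $\Ext^1(L_k,L_j)$ vanishes.
\end{enumerate}
\end{proposition}

\begin{proof}
The dg algebra $\Mor(P,P)$ is connective and Morita equivalent to $\E$. Hence
\[
\Lambda/[\Lambda,\Lambda]\cong HH_0(\E)\cong\cC^m.
\]
This space surjects onto $\Lambda/\rad\Lambda\cong\cC^m$, so $\rad\Lambda\subset[\Lambda,\Lambda]$. In other words, every trace on $\Lambda$ vanishes on the radical.

Write $\Lambda$ as a path algebra modulo an admissible ideal $I$. The coefficient of a loop would be a trace on the path algebra which vanishes on $I$ and not on the radical. So there are no loops, and $\Ext^1(L_j,L_j)=0$. Now \eqref{eq:CY} shows that $\Ext^1(FL_j,FL_j)=0$, and also that
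\begin{equation}\label{eq:inj}
F:\Ext^2(L_j,L_j)\longrightarrow\Ext^2(FL_j,FL_j)\quad\text{is injective for all }j.
\end{equation}

For (2), consider a Yoneda product of two degree one classes $L_j\to L_k\to L_j$, or $L_k\to L_j\to L_k$. It is killed by $F$, because it factors through a shift of $L_k$. By \eqref{eq:inj} it vanishes. Since $\Ext^2_\Lambda$ embeds in $\Ext^2_\E$, it also vanishes in $\operatorname{mod}\Lambda$.

The Yoneda product on $\Ext^1_\Lambda$ is dual to the map which takes a relation to its quadratic part. Therefore, if $a,b$ are arrows in opposite directions between $j$ and $k$, no element of $I$ involves the path $ab$ or the path $ba$. The sum of the coefficients of $ab$ and $ba$ is then a trace on $\Lambda$ which is non-zero on the radical. This contradicts (1).
\end{proof}

\section{Cluster categories from exact silting objects}\label{sec:exact}

We keep the notation of Section \ref{sec:directed} and put
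\[
\C:=\{X\in\D^{\le0}:\Theta X\in\D^{\ge1}\}.
\]

\begin{definition}\label{def:exact}
A basic silting object $P$ of $\E$ is \emph{exact} if $FL_j\in\A$ for all $j$, or equivalently if $F$ is $t$-exact. An index $j$ is \emph{mutable} if $FL_j\simeq0$, and \emph{frozen} otherwise. We write $P_{\rm fr}$ for the sum of the frozen summands.
\end{definition}

Throughout this section and the next, $P$ is exact, $T=FP$ and $T_j=FP_j$. An object of the heart is killed by $F$ if and only if all its composition factors are mutable, that is, if and only if it receives no non-zero map from $P_{\rm fr}$.

\subsection{The canonical lift}

For $X\in\C$ put $\wt X:=\tau_{\le0}GX$.

\begin{proposition}\label{prop:lift}
The following statements hold.
\begin{enumerate}
\item[(1)] If $E$ is two-term, then $E\simeq\tau_{\le0}GFE$. Moreover $T\in\C$.
\item[(2)] For $X\in\C$, the object $\wt X$ is two-term and $F\wt X\simeq X$. It lies in $\add P$ if and only if $\Ext^1(T,X)=0$.
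\item[(3)] For $X\in\C$ we have $FH^1(GX)=0$, and $FH^2(GX)\cong H^1(\Theta X)$ naturally in $X$.
\item[(4)] For $X,Y\in\C$, the functor $F$ gives $\Ext^r(\wt X,\wt Y)\cong\Ext^r(X,Y)$ for $r\le0$, and there is an exact sequence
\[
0\to\Ext^1(\wt X,\wt Y)\to\Ext^1(X,Y)\to\Ext^1(\wt Y,\wt X)^*\to0.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
For $E\in\E^{\le0}$ let $Z=\cof(E\to GFE)$. By \eqref{eq:CY} we have $\Ext^r(L_j,Z)\cong\Ext^{2-r}(E,L_j)^*$. With (S2) this gives
\begin{equation}\label{eq:Z}
E\text{ is two-term}\iff Z\in\E^{\ge1},\qquad\quad E\in\add P\iff Z\in\E^{\ge2}.
\end{equation}
The first claim of (1) follows. The counit splits the map $FE\to FGFE$, so $\Theta FE\simeq FZ[1]$. For $E=P$ this lies in $\D^{\ge1}$, by \eqref{eq:Z} and $t$-exactness. As $T\in\D^{\le0}$, we get $T\in\C$.

Now let $X\in\C$. In the triangle $\Theta X[-1]\to FGX\to X$, the first term lies in $\D^{\ge2}$ and the third in $\D^{\le0}$. The long exact cohomology sequence gives
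\[
\tau_{\le0}FGX\simeq X,\qquad H^1(FGX)=0,\qquad H^2(FGX)\cong H^1(\Theta X).
\]
Since $F$ is $t$-exact, this proves (3) and $F\wt X\simeq X$. Under this last equivalence, $\wt X\to GX$ is the unit of the adjunction, so its cofiber $Z$ is $\tau_{\ge1}GX$. Part (2) now follows from \eqref{eq:Z} and $\Hom(P,H^1GX)=\Ext^1(T,X)$.

Finally, $\Ext^{\ge2}$ vanishes between two-term objects, so (4) is the long exact sequence of \eqref{eq:CY}.
\end{proof}

\subsection{The Frobenius structure}

\begin{theorem}\label{thm:frob}
Suppose that $\E$ has an exact silting object $P$.
\begin{enumerate}
\item[(1)] The object $T$ is basic and cluster-tilting in $\C$, and $\E\simeq\per\,\tau_{\le0}\Mor(T,T)$.
\item[(2)] The category $\C$ is Frobenius, with projective-injective objects $\add T_{\rm fr}$, where $T_{\rm fr}=FP_{\rm fr}$.
\item[(3)] Every basic silting object with $P_{\rm fr}$ as a summand is exact, with the same frozen summands. Every basic maximal rigid object of $\C$ is the image under $F$ of such a silting object.
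\end{enumerate}
\end{theorem}

\begin{proof}
(1) By Proposition \ref{prop:lift} we have $\wt T\simeq P$, the object $T$ is rigid, and $\Ext^1(T,X)=0$ implies $X\simeq F\wt X\in\add T$. Part (4) of that proposition shows that $F$ induces a quasi-isomorphism $\tau_{\le0}\Mor(P,P)\to\tau_{\le0}\Mor(T,T)$.

(2) For $X\in\C$ we have $\Ext^1(T_{\rm fr},X)=\Hom(P_{\rm fr},H^1GX)$, which vanishes by Proposition \ref{prop:lift}.(3). So $T_{\rm fr}$ is projective, and it is injective by duality.

Let $X'\to Y\to X$ be a triangle in which $Y\to X$ is a right $\add T_{\rm fr}$-approximation. Then $\Theta X'\in\D^{\ge1}$. The map $\Hom(P_{\rm fr},\wt Y)\to\Hom(P_{\rm fr},\wt X)$ is surjective, so the cokernel of $H^0\wt Y\to H^0\wt X$ is killed by $F$. Hence $H^0Y\to H^0X$ is surjective and $X'\in\D^{\le0}$. Thus $X'\in\C$, and $\C$ has enough projectives.

Let $X\to Y\to X''$ be a triangle in which $X\to Y$ is a left $\add T_{\rm fr}$-approximation. Then $X''\in\D^{\le0}$. By duality, $\Ext^2(T_{\rm fr},X)\to\Ext^2(T_{\rm fr},Y)$ is injective. So the kernel of $H^2GX\to H^2GY$ is killed by $F$. By Proposition \ref{prop:lift}.(3), the map $H^1\Theta X\to H^1\Theta Y$ is injective, and $\Theta X''\in\D^{\ge1}$. Thus $X''\in\C$, and $\C$ has enough injectives.

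If $X$ is projective or injective, then the corresponding triangle splits and $X\in\add T_{\rm fr}$.

(3) Let $P'$ be basic silting, with $P'_i=P_i$ for all frozen $i$, and with simples $L'_j$. For frozen $i$, the dimension of $\Ext^r(P_i,L'_j)$ is the multiplicity of $L_i$ in $H^r(L'_j)$. If $j$ is mutable, the cohomology of $L'_j$ therefore has no frozen composition factor. If $j$ is frozen, it has exactly one, namely $L_j$ in degree $0$. In both cases $FL'_j\simeq FL_j$, so $P'$ is exact.

A basic maximal rigid object $T'$ contains $T_{\rm fr}$. Its lift $\wt T'$ is two-term and rigid, so by (S3) it is a summand of a basic silting object $P'$. This $P'$ contains $P_{\rm fr}$, so it is exact. By (1), $FP'$ is a basic rigid object of $\C$ containing $T'$, and maximality gives $T'\simeq FP'$.
\end{proof}

\subsection{Mutation}

The quiver of $T$ has $\dim\Ext^1(L_k,L_j)$ arrows from $j$ to $k$. For $k$ mutable and $j$ arbitrary, put $b_{jk}:=\chi(L_j,L_k)$. By Lemma \ref{lem:CY},
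\[
b_{jk}=-\chi(L_k,L_j)=\dim\Ext^1(L_k,L_j)-\dim\Ext^1(L_j,L_k).
\]
By Proposition \ref{prop:loops}.(2), the quiver has exactly $[b_{jk}]_+$ arrows $j\to k$ and $[-b_{jk}]_+$ arrows $k\to j$.

\begin{proposition}\label{prop:mut}
Let $k$ be mutable and let $P'$ be the left mutation of $P$ at $k$. Then $P'$ is exact, and $T$ and $\mu_kT:=FP'$ are the only two basic cluster-tilting objects which contain $T/T_k$. The matrix of $\mu_kT$ is the Fomin--Zelevinsky mutation of $(b_{jl})$ at $k$. Moreover,
\begin{equation}\label{eq:classes}
[P'_k]=-[P_k]+\sum_j[-b_{jk}]_+[P_j],\qquad\quad[L_k]=-\sum_jb_{jk}[P_j].
\end{equation}
\end{proposition}

\begin{proof}
Exactness is Theorem \ref{thm:frob}.(3). A basic cluster-tilting object has $m$ summands, by the same result. If it contains $T/T_k$, its lift is thus a two-term silting object containing $P/P_k$, and so equals $P$ or $P'$ by (S3). These two cases are distinct by Proposition \ref{prop:lift}.(1).

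The formulas \eqref{eq:classes} follow from (S4) and (S1). Passing to dual bases gives $[L'_k]=-[L_k]$, and $[L'_j]=[L_j]+[-b_{jk}]_+[L_k]$ for $j\ne k$. Hence the $k$th row and column of the matrix change sign, and for $j,l\neq k$ we have
\[
b'_{jl}=b_{jl}+[-b_{jk}]_+b_{kl}+b_{jk}[b_{kl}]_+.\qedhere
\]
\end{proof}

\subsection{The potential}

We use the following structure theorem, see \cite[Section 10.2]{KS09}, \cite[Section 8.1]{KS08} and \cite{VdB}. Let $\K$ be a proper dg category over $\cC$ with a right $3$-Calabi--Yau structure. Suppose that it has a bounded $t$-structure whose heart has finite length and finitely many simples. Then $\K\simeq D^{\rm fd}(\widehat\Gamma(Q,W))$, where $Q$ is the $\Ext^1$-quiver of the simples and $W$ has no terms of length less than $3$. The heart corresponds to the finite-dimensional modules over the completed Jacobian algebra $J(Q,W)$.

Recall from \cite{DWZ1} that $W$ is rigid if every cycle is cyclically equivalent to an element of the Jacobian ideal.

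\begin{proposition}\label{prop:pot}
Let $Q$ be the mutable part of the quiver of $T$. Then $\K\simeq D^{\rm fd}(\widehat\Gamma(Q,W))$ for a rigid potential $W$, with the mutable $L_k$ corresponding to the simple modules. The algebra $J(Q,W)$ is the stable endomorphism algebra of $T$. Any rigid potential on $Q$ is right equivalent to $W$.
\end{proposition}

\begin{proof}
As $F$ is $t$-exact, the $t$-structure restricts to $\K$. Its heart is $\operatorname{mod}\overline\Lambda$, where $\overline\Lambda$ is the quotient of $\Lambda\cong\End(T)$ by the frozen idempotents. This quotient is the stable endomorphism algebra, by Theorem \ref{thm:frob}.(2). Lemma \ref{lem:CY} and the structure theorem provide $W$.

The basic pseudocompact algebras $J(Q,W)$ and $\overline\Lambda$ have equivalent categories of finite-dimensional modules, so they are isomorphic. By Proposition \ref{prop:loops}.(1), the radical of $\overline\Lambda$ consists of sums of commutators. This says that $W$ is rigid.

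For uniqueness, let $\mathfrak m$ be the arrow ideal. Let $\mathbb V_N$ be the vector space of potentials modulo cyclic equivalence and $\mathfrak m^N$. Let $\mathbb G_N$ be the algebraic group of automorphisms of $\cC Q/\mathfrak m^N$ which fix the vertices. The tangent space to the orbit of a potential $W'$ is spanned by the elements $u\,\partial_aW'$, where $u$ is a path parallel to the arrow $a$. Since $Q$ has no loops, this span is the image of the Jacobian ideal.

The orbit of a rigid potential is therefore open in $\mathbb V_N$, and any two rigid potentials lie in the same orbit. The elements of $\mathbb G_N$ taking one to the other form a coset of a closed subgroup. The images of these cosets in a fixed $\mathbb G_N$ form a descending chain of non-empty closed subsets, which stabilizes. Hence the inverse limit of the cosets is non-empty, and any of its elements is a right equivalence.
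\end{proof}

\section{The character}\label{sec:char}

Let $x_1,\dots,x_m$ be variables. For $c=\sum c_j[P_j]\in K_0(\E)$ write $x^c=\prod x_j^{c_j}$. For $X\in\C$ put $M=H^1(GX)$. This is the $\End(T)$-module $\Ext^1(T,X)$, and it has only mutable composition factors. Following \cite{CCh,Pal}, define
\begin{equation}\label{eq:phi}
\varphi^T_X:=\sum_e\chi_{\rm top}(\Gr_eM)\ x^{[\wt X]-\sum_ke_k[L_k]},
\end{equation}
where $\Gr_eM$ is the variety of submodules with dimension vector $e$.

This Laurent polynomial depends only on $X$ and $T$. Indeed, $[\wt X]$ is the index $[T^0]-[T^1]$ of a triangle $T^1\to T^0\to X$ with $T^i\in\add T$, and $[L_k]$ is read from the quiver by \eqref{eq:classes}. We have $\varphi^T_{T_j}=x_j$. We also have $\varphi^T_{X\oplus Y}=\varphi^T_X\varphi^T_Y$, by the usual torus fixed point argument \cite{CCh}.

The next proposition is a counterpart of \cite[Lemma 5.2]{DWZ2}. We prove it directly with $t$-structures.

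\begin{proposition}\label{prop:inv}
Let $k$ be mutable. Put $x'_j=x_j$ for $j\ne k$, and
\[
x_kx_k'=\prod_jx_j^{[b_{jk}]_+}+\prod_jx_j^{[-b_{jk}]_+}.
\]
Then $\varphi_X^T(x)=\varphi_X^{\mu_kT}(x')$ for every $X\in\C$.
\end{proposition}

\begin{proof}
Write $L=L_k$ and $y=x^{-[L]}$, and let $P'$ be the left mutation of $P$. Primes refer to $P'$. By \eqref{eq:classes}, $x'_k=x^{[P'_k]}(1+y)$. The coefficient of $[P'_k]$ in a class $c$ is $\chi(c,L[1])$. Hence
\begin{equation}\label{eq:subst}
x'^{\,c}=x^c(1+y)^{-\chi(c,L)},\qquad\text{and in particular}\quad x'^{\,-[L]}=y.
\end{equation}

Call a triangle $E\to GX\to Z$ a \emph{section} if $E\in\E^{\le1}$ and $Z\in\E^{\ge1}$. Then $N=H^1E$ is a submodule of $M$, and
\[
\tau_{\le0}E\simeq\wt X,\qquad H^1Z=M/N,\qquad[E]=[\wt X]-[N],\qquad FE\simeq X.
\]
Every submodule $N$ arises in this way, by pulling back $\tau_{\le1}GX\to M[-1]$ along $N[-1]$.

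Let $\mathcal Z$ be the variety of $\End(P/P_k)$-submodules of $\Ext^1(P/P_k,GX)$. It is the same for $P$ and $P'$. Consider the morphism $N\mapsto\Hom(P/P_k,N)$ from the variety of submodules of $M$ to $\mathcal Z$. Its fiber over $z$ has a smallest element $N_z$, characterized by $\Hom(N_z,L)=0$. It has a largest element $N^z$, characterized by $\Hom(L,M/N^z)=0$. As $L$ is rigid, $N^z/N_z\cong L^{d}$, with
\[
d=\dim\Hom(L,M/N_z)=\dim\Hom(N^z,L).
\]
So the fiber is the variety of all subspaces of $\cC^d$. Let $E\to GX\to Z$ be the section with $H^1E=N_z$. The fiber over $z$ contributes $x^{[E]}(1+y)^d$ to \eqref{eq:phi}.

We have $\Mor(L,GX)=\Mor(FL,X)\simeq0$. With Lemma \ref{lem:CY} this gives
\[
\Ext^r(L,Z)\cong\Ext^{r+1}(L,E)\cong\Ext^{2-r}(E,L)^*.
\]
Hence $\Ext^{\ge2}(E,L)=0$ and $\dim\Ext^1(E,L)=d$. Also $\Ext^{<0}(E,L)=0$, because $E\in\E^{\le1}$ and $\Hom(N_z,L)=0$. Therefore
\begin{equation}\label{eq:dd}
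\chi(E,L)=d'-d,\qquad\text{where }d':=\dim\Hom(E,L).
\end{equation}

By (S4), the same triangle is a section for $P'$. It gives a submodule $N'\subset M'$ over the same point $z$. For the simple $L'=L[1]$ we have
\[
\Hom(L',M'/N')=\Hom(L,Z)=0,\qquad\Hom(N',L')=\Hom(E,L).
\]
So $N'$ is the largest element of its fiber, and that fiber is the variety of subspaces of $\cC^{d'}$. A submodule of $N'$ with quotient $L'^{\,r}$ has exponent $[E]-r[L]$. Thus the fiber contributes $x'^{[E]}(1+y)^{d'}$ to $\varphi^{\mu_kT}_X$.

By \eqref{eq:subst} and \eqref{eq:dd}, the two contributions are equal. They are constructible functions of $z$, and we conclude by integrating over $\mathcal Z$ with respect to the Euler characteristic.
\end{proof}

\section{Exactness for weave schobers}\label{sec:weaves}

Let $\w:\beta\to\delta$ be a Demazure weave. If $p_j$ is the move $\eta ss\eta'\to\eta s\eta'$, put $V_j:=\Phi_{\eta'}S_s$. Let $\E_\w$ be the directed category of $V_1,\dots,V_m$. In Type A it is the category of global sections of the weave schober, the $\Delta_j$ are the standard thimbles, and $F$ is evaluation at the external edge \cite[Sections 3.1 and 7.3]{CC}.

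Let $L_j$ and $P_j$ be the objects that Lemma \ref{lem:glued} attaches to $(\Delta_1,\dots,\Delta_m)$. The $L_j$ are the categorical Lusztig cycles \cite[Section 8.1]{CC}.

At $p_j$ we have $\Phi_{\eta ss\eta'}\simeq\Tw_{V_j}^{-1}\Phi_{\eta s\eta'}$, and braid moves do not change $\Phi$. By Lemma \ref{lem:theta},
\begin{equation}\label{eq:CCbeta}
\Theta X\simeq\Phi_\delta\Phi_\beta^{-1}X,\qquad\text{so}\qquad\C=\C_\beta.
\end{equation}
We must show that $P$ is exact. The filtrations and propagation rules that we need are due to \cite[Sections 5--6]{CC} in Type A. We derive them from $t$-structures, which works for any graph.

\subsection{Filtrations from positive words}

Put $\U=\D^{\le0}$. For a word $\beta=s_{i_1}\cdots s_{i_\ell}$ define
\[
\U_j:=\Phi_{s_{i_{j+1}}\cdots s_{i_\ell}}\U,\qquad B_j:=\Phi_{s_{i_{j+1}}\cdots s_{i_\ell}}S_{i_j},\qquad\I_\beta:=\U\cap(\Phi_\beta\U)^\perp.
\]
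The class of $B_j$ is the root $r_j$ of Section \ref{ssec:weaves}.

\begin{lemma}\label{lem:filt}
The following statements hold.
\begin{enumerate}
\item[(1)] We have $\Phi_\beta\U=\U_0\subset\dots\subset\U_\ell=\U$ and $\I_\beta=\add B_1*\dots*\add B_\ell$. Each $X\in\I_\beta$ has a unique filtration with graded pieces $B_1^{a_1},\dots,B_\ell^{a_\ell}$. We call the $a_j$ the \emph{weights} of $X$.
\item[(2)] If $i<j$, then $\Ext^{\le0}(B_i,B_j)=0$.
\item[(3)] If $\beta$ is reduced, then $\I_\beta\subset\A$.
\item[(4)] For any $\beta$ we have $\C_\beta\subset\I_\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The object $\Tw_{S_i}^{-1}S_i$ is $S_i[1]$. For $j\ne i$, the object $\Tw_{S_i}^{-1}S_j$ is the universal extension of $S_j$ by copies of $S_i$, and it has no non-zero map to $S_i$. So $\Tw_{S_i}^{-1}\A$ is contained in the tilt of $\A$ at the torsion-free class $\add S_i$. Two nested hearts of bounded $t$-structures coincide. Transporting this by an autoequivalence gives
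\[
\U_{j-1}=\{X\in\U_j:\Hom(X,B_j)=0\},\qquad\U_j\cap\U_{j-1}^\perp=\add B_j.
\]
Parts (1) and (2) follow, the filtration being given by the truncations for the aisles $\U_j$.

For (3), suppose by descending induction that $\U[1]\subset\U_j$. The heart of $\U_j$ is then a tilt of $\A$, so its simple object $B_j$ lies in $\A$ or in $\A[1]$. Since $\beta$ is reduced, the root $r_j$ is positive, and so $B_j\in\A$. It follows that $\U[1]\subset\U_{j-1}$.

For (4), we have $\C_\beta=\U\cap(\Phi_\beta\Phi_\delta^{-1}\U)^\perp$, and $\U\subset\Phi_\delta^{-1}\U$ by (1).
\end{proof}

\begin{lemma}[Mukai's lemma]\label{lem:mukai}
Let $X'\to X\to X''$ be a triangle in $\D$, with $X$ rigid and $\Hom(X',X'')=0$. Then $X'$ and $X''$ are rigid.
\end{lemma}

\begin{proof}
The complex $\Mor(X,X)$ has a three-step filtration. Its bottom piece is $\Mor(X'',X')$, its middle piece is $\Mor(X',X')\oplus\Mor(X'',X'')$, and its top piece is $\Mor(X',X'')$. Both $H^0$ of the top piece and $H^2$ of the bottom piece vanish, the latter by duality. So $H^1$ of the middle piece is a subquotient of $\Ext^1(X,X)$.
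\end{proof}

\subsection{Propagation along the weave}

\begin{proposition}\label{prop:prop}
Let $\beta\to\beta'$ be one move of a weave, and let $X\in\I_\beta$ be rigid. Put $X'=X$ for a braid move, and $X'=\sigma_V X$ for a trivalent vertex with spherical object $V$. Then $X'\in\I_{\beta'}$, and its weights are obtained from those of $X$ by the rules \eqref{eq:trop}.
\end{proposition}

\begin{proof}
Write $\beta=\eta\kappa\eta'$, where the move acts on $\kappa$. Truncation filters $X$ with pieces
\[
X_L\in\Phi_{\kappa\eta'}\I_\eta,\qquad X_M\in\Phi_{\eta'}\I_\kappa,\qquad X_R\in\I_{\eta'}.
\]
The piece $X_M$ is rigid, by two applications of Lemma \ref{lem:mukai}.

\smallskip\noindent{\bf Braid moves.} The three pieces are the same for both words, so we may assume that $\beta=\kappa$. If $\kappa=st$ with $s,t$ commuting, then $\I_\kappa=\add(S_s\oplus S_t)$ and the two weights are exchanged.

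If $\kappa=sts$, then $\I_\kappa$ is the module category of the preprojective algebra of type $A_2$. Thus
\[
X\simeq S_t^{\,a}\oplus S_s^{\,b}\oplus M_t^{\,c}\oplus M_s^{\,d},
\]
where $M_i$ is the indecomposable of length two with top $S_i$. Rigidity forces $ab=0$. The weights are $(a+d,\,c,\,b+d)$ for $sts$ and $(b+c,\,d,\,a+c)$ for $tst$. These are related by \eqref{eq:trop}.

\smallskip\noindent{\bf Trivalent vertices.} The two letters of $\kappa=ss$ have objects $V[1]$ and $V$. Lemma \ref{lem:filt}.(2) gives $\Ext^{\le0}(V,X_R)=0$. It also gives $\Ext^{\le0}(X_L,V[1])=0$, that is, $\Ext^{\ge1}(V,X_L)=0$.

The functor $\sigma_V$ preserves a triangle $Y'\to Y\to Y''$ whenever the connecting map $\Hom(V,Y'')\to\Ext^1(V,Y')$ is zero. By the two vanishing statements, $\sigma_VX$ is filtered with pieces
\[
\sigma_VX_L\simeq\Tw_VX_L\in\Phi_{s\eta'}\I_\eta,\qquad\sigma_VX_M,\qquad\sigma_VX_R\simeq X_R.
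\]
Let $a,b$ be the weights on $\kappa$, and let $N$ be the non-split extension $V[1]\to N\to V$. Then $X_M\simeq V[1]^{a-c}\oplus N^c\oplus V^{b-c}$ for some $c$. As $V\oplus V[1]$ is not rigid, $c=\min(a,b)$. We have $\sigma_VV\simeq\sigma_V(V[1])\simeq0$. The complex $\Mor(V,N)$ is $\cC[1]\oplus\cC[-2]$, so $\sigma_VN\simeq V$. Hence $\sigma_VX_M\simeq V^{\min(a,b)}$.
\end{proof}

\begin{theorem}\label{thm:exact}
The silting object $P$ of a Demazure weave is exact. An index $i$ is frozen in the sense of Definition \ref{def:exact} if and only if the vertex $p_i$ is frozen.
\end{theorem}

\begin{proof}
For $0\le h<i$ put $X_{i,h}=\sigma_{V_{h+1}}\cdots\sigma_{V_{i-1}}V_i$. By Lemma \ref{lem:glued}, this is the image of a simple object in the directed category of $V_{h+1},\dots,V_m$. So it is rigid, by Proposition \ref{prop:loops}.(1).

Just below $p_i$, the object $X_{i,i-1}=V_i$ has the weights of $\gamma_i$. By Proposition \ref{prop:prop} and induction, $X_{i,h}$ has the weights of $\gamma_i$ on every slice that has exactly $h$ trivalent vertices below it. In particular, $FL_i\simeq X_{i,0}$ lies in $\I_\delta$, which is contained in $\A$. It vanishes exactly when $\gamma_i$ vanishes on $\delta$.
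\end{proof}

\begin{example}
(1) For $\beta=s^3$ in type $A_1$, the category $\C_\beta$ has three indecomposables: $S$, $S[1]$ and the projective object $N$. The exchange triangles are $S[1]\to N\to S$ and $S\to0\to S[1]$. They give $\varphi_S\varphi_{S[1]}=\varphi_N+1$. The second triangle is not a short exact sequence in any heart.

(2) Let $\Gamma$ be of type ADE and $v\le w$. Choose a reduced word $u$ such that $vu$ is a reduced word for $w_0$, and put $\beta=wu$. Then $X(\beta)$ is an open Richardson variety. Since $\Phi_{w_0}\U=\U[1]$, the functor $\Phi_u^{-1}[1]$ identifies $\C_\beta$ with $\Phi_v\U\cap(\Phi_w\U)^\perp$. This is the intersection in $\A$ of a torsion class attached to $v$ and a torsion-free class attached to $w$. Up to duality and conventions, it is the category of \cite{Lec}.\qed
\end{example}

\section{Intersection numbers as Euler characteristics}\label{sec:int}

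The \emph{class} of a cycle on a slice is $\sum_ja_jr_j\in K_0(\D)$. Call a cycle \emph{balanced} if its class does not change across $4$- and $6$-valent vertices. Let $\xi_h=[V_h]$, and let $z_h$ be the class just above $p_h$. We will see in the next proof that the class just below $p_h$ has the form $z_h+v_h\xi_h$, with $v_h\in\Z$.

\begin{lemma}\label{lem:int}
For two balanced cycles,
\[
\langle c,c'\rangle=\sharp_\beta-\sharp_\delta+\tfrac12\sum_{h=1}^mv_h\wedge(\xi_h,z_h).
\]
\end{lemma}

\begin{proof}
Write $\sharp^+$ and $\sharp^-$ for the forms on the slices just above and just below a vertex. Consider first a $4$- or $6$-valent vertex. The roots on the other edges do not change, and neither does the total class of the incident edges. So only pairs of incident edges contribute to $\sharp^+-\sharp^-$. Their roots are orthogonal in the $4$-valent case. In the $6$-valent case they satisfy $(r_1,r_2)=(r_2,r_3)=1$ and $(r_1,r_3)=-1$. In both cases $\sharp=\sharp^+-\sharp^-$.

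Now consider a trivalent vertex with weights $a,b,e$, and drop the index $h$. The incident edges have roots $-\xi,\xi,\xi$. Let $z_L$ and $z_R$ be the classes of the parts of the upper slice to the left and to the right of the vertex. Put
\[
d=b-a,\qquad\lambda=(\xi,z_L),\qquad r=(\xi,z_R).
\]
Going down, the roots on the left are reflected in $\xi$ and those on the right do not change. Hence
\[
v=e-d-\lambda,\qquad(\xi,z)=\lambda+2d+r.
\]
Up to a common term, coming from pairs of non-incident edges, the two forms are
\[
2\sharp^+=\lambda\wedge d+d\wedge r-2\,a\wedge b,\qquad\quad2\sharp^-=-\lambda\wedge r-\lambda\wedge e+e\wedge r.
\]
On the other hand,
\[
v\wedge(\xi,z)=-\lambda\wedge(d+e+r)+(e-d)\wedge r+2\,e\wedge d.
\]
Adding these expressions gives
\[
2(\sharp^+-\sharp^-)+v\wedge(\xi,z)=2(e\wedge d-a\wedge b)=2\sharp.
\]
The lemma follows by summing over all vertices.
\end{proof}

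\begin{proposition}\label{prop:quiver}
We have $\varepsilon_{ij}=\frac12\big(\chi(L_i,L_j)-\chi(L_j,L_i)\big)$. In particular $\varepsilon_{jk}=b_{jk}$ whenever $k$ is mutable.
\end{proposition}

\begin{proof}
The class of $\gamma_i$ on a slice is $[X_{i,h}]$, so $\gamma_i$ is balanced. By the construction of $L_i$, its numbers $v_h$ are determined by $[L_i]=\sum_hv_h[\Delta_h]$, and $z_h=\sum_{q>h}v_q\xi_q$. Lusztig cycles vanish on $\beta$. Thus Lemma \ref{lem:int} gives
\[
\varepsilon_{ij}=\tfrac12\sum_{h<q}(v_h\wedge v_q)\,(\xi_h,\xi_q).
\]
The claim follows because $\chi(\Delta_h,\Delta_q)$ equals $(\xi_h,\xi_q)$, $1$ or $0$ for $h<q$, $h=q$ or $h>q$ respectively.
\end{proof}

We now recall the dual Lusztig cycles. For $h\ge j$ put
\[
P_{j,h}=\nu_{\Delta_h}\cdots\nu_{\Delta_{j+1}}\Delta_j,\qquad Y_{j,h}=FP_{j,h}=\nu_{V_h}\cdots\nu_{V_{j+1}}V_j,
\]
and let both objects be zero for $h<j$. Let $\eta$ be a slice with exactly $h$ trivalent vertices below it. Apply Theorems \ref{thm:exact} and \ref{thm:frob} to the part of $\w$ below $\eta$. They show that $Y_{j,h}$ is a rigid object of $\C_\eta\subset\I_\eta$. By definition, the weights of $\rho_j$ on $\eta$ are those of $Y_{j,h}$. In Type A this is the cycle of \cite[Section 9.3]{CC}.

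These weights are consistent from one slice to the next. Indeed, $\Mor(\Delta_h,P_{j,h})$ and $\Mor(P_{j,h},\Delta_h)$ both lie in degrees $\le0$. By \eqref{eq:CY}, the former is therefore $\tau_{\le0}\Mor(V_h,Y_{j,h})$. The cofiber of $\Mor(\Delta_h,P_{j,h})\otimes\Delta_h\to P_{j,h}$ is $P_{j,h-1}$. Hence $\sigma_{V_h}Y_{j,h}\simeq Y_{j,h-1}$, and Proposition \ref{prop:prop} applies.

\begin{proof}[Proof of Theorem \ref{thm:3}]
Write $[L_i]=\sum v_h[\Delta_h]$ and $[P_j]=\sum u_h[\Delta_h]$. The cycle $\rho_j$ is balanced. Its class just above $p_h$ is $\sum_{q\le h}u_q\xi_q$, and this changes by $-u_h\xi_h$ across $p_h$. The cycle $\gamma_i$ vanishes on $\beta$ and $\rho_j$ vanishes on $\delta$, so both boundary terms in Lemma \ref{lem:int} are zero. Therefore
\begin{align*}
\langle\gamma_i,\rho_j\rangle&=\tfrac12\sum_h\Big(v_h\sum_{q\le h}u_q(\xi_h,\xi_q)+u_h\sum_{q>h}v_q(\xi_h,\xi_q)\Big)\\
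&=\sum_hu_hv_h+\sum_{q<h}u_qv_h(\xi_q,\xi_h)=\chi(P_j,L_i)=\delta_{ij}.\qedhere
\end{align*}
\end{proof}

\section{Proofs of Theorems \ref{thm:1} and \ref{thm:2}}\label{sec:proofs}

It remains to compare different weaves. In Type A, the corresponding statement for simple-minded collections is \cite[Theorem 2]{CC}. The description of the aisle in Lemma \ref{lem:glued} gives a short proof.

\begin{proposition}\label{prop:moves}
A weave equivalence preserves $T_\w$, together with the labeling of its summands by trivalent vertices. A weave mutation mutates $T_\w$ at the upper of its two trivalent vertices.
\end{proposition}

\begin{proof}
A local equivalence involving at most one trivalent vertex does not change the sequence $(V_j)$, cf.~\cite[Section 3.2]{CC}. This follows from the braid relations and two identities: $\Phi_{ts}S_s\simeq S_t$ if $m_{st}=3$, and $\Phi_tS_s\simeq S_s$ if $m_{st}=2$.

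Two moves remain. The first exchanges the heights of two unrelated vertices $p_i,p_{i+1}$, and we may assume that $p_i$ is on the left. The second is a weave mutation, and we may assume that $p_{i+1}$ merges the two rightmost letters of $sss$. In both cases $(V_i,V_{i+1})$ is replaced by $(V_{i+1},\Tw_{V_{i+1}}^{-1}V_i)$. This pair is the image under $F$ of the mutated exceptional pair $(\Delta_{i+1},\Delta')$, where
\[
\Delta'=\fib\big(\Delta_i\to\Mor(\Delta_i,\Delta_{i+1})^*\otimes\Delta_{i+1}\big).
\]
By Lemma \ref{lem:glued}, the new object $T_{\w'}$ is the image under $F$ of the silting object of the mutated collection in $\E_\w$. It suffices to compare the aisles generated by the two collections.

For a height exchange, $V_i$ and $V_{i+1}$ are the objects of two letters of one word, with $V_i$ on the left. By Lemma \ref{lem:filt}.(2), $\Ext^{\le0}(\Delta_i,\Delta_{i+1})=0$. So each of $\Delta_i$ and $\Delta'$ is an extension of the other and of objects $\Delta_{i+1}[r]$ with $r\ge0$. The two aisles coincide.

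For a weave mutation, $V_i=V_{i+1}$ and $\Mor(\Delta_i,\Delta_{i+1})\simeq\cC\oplus\cC[-2]$. The object $L=\cof(\Delta_i\to\Delta_{i+1})$ is killed by $F$. The lower semi-twists thus fix it, and $L=L_{i+1}$. There are triangles
\[
L[-1]\to\Delta_i\to\Delta_{i+1},\qquad\quad\Delta_{i+1}[1]\to\Delta'\to L[-1].
\]
They show that the new aisle is generated by the old one and $L[-1]$. By (S4), it is the aisle of the right mutation at $i+1$. Proposition \ref{prop:mut}, applied to this right mutation, gives $T_{\w'}\simeq\mu_{i+1}T_\w$.

Finally, $L_j$ is the only simple whose class lies in $[\Delta_j]+\sum_{h<j}\Z[\Delta_h]$, and $[\Delta']\in[\Delta_i]+\Z[\Delta_{i+1}]$. In both cases, this shows that the labels are as stated.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
By Theorem \ref{thm:exact} and \eqref{eq:CCbeta}, Sections \ref{sec:exact} and \ref{sec:char} apply with $\C=\C_\beta$ and $T=T_\w$. Part (1) follows from Theorem \ref{thm:frob} and Propositions \ref{prop:loops} and \ref{prop:mut}. Part (2) follows from Theorems \ref{thm:frob} and \ref{thm:exact} and Proposition \ref{prop:quiver}.

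For (3), define $\varphi_X:=\varphi^{T_\w}_X(A_1,\dots,A_m)$. By Propositions \ref{prop:mut} and \ref{prop:quiver}, any sequence of mutations produces a cluster-tilting object $T'$ and a seed $(A')$ with the same exchange matrix. By Proposition \ref{prop:inv} we have $\varphi_X=\varphi_X^{T'}(A')$. So $\varphi_X$ is a Laurent polynomial in every seed, and it lies in $\cC[X(\beta)]$ by Theorem \ref{thm:CGG}. That theorem and Proposition \ref{prop:moves} show that $\varphi$ does not depend on $\w$.

We have $\varphi_{T'_j}=A'_j$, so reachable rigid objects map onto the cluster monomials. The classes $[L_k]$ are linearly independent. Hence $[\wt X]$ can be recovered from \eqref{eq:phi} as its leading exponent. If $X$ is rigid, this class determines $\wt X$ by (S3), and so it determines $X$. This proves injectivity.

Finally, the cluster algebra is spanned by products of cluster variables divided by frozen monomials. These are of the form $\varphi_X/\varphi_Y$ with $Y$ projective.
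\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
By Theorem \ref{thm:frob}.(3), $T\simeq FP'$ for an exact silting object $P'$ of $\E_\w$. Parts (1) and (2) are Theorem \ref{thm:frob}.(1) and Proposition \ref{prop:pot}, applied to $P'$.

For (3), let $\E'$ be the directed category of $V'_1,\dots,V'_n$. By Lemma \ref{lem:theta}, its category $\C$ is again $\C_\beta$. By Theorem \ref{thm:frob}.(1), an exact silting object of $\E'$ gives a basic cluster-tilting object $T'\in\C_\beta$ with $\E'\simeq\per\,\tau_{\le0}\Mor(T',T')$. By (1), this category is equivalent to $\E_\w$.
\end{proof}

\end{document}
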